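\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\divg}{\operatorname{div}}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\cA}{\mathcal A}
\newcommand{\cP}{\mathcal P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\par\medskip\noindent\textit{#1.}\quad}
\title{Implosion for 3D spherically symmetric compressible Navier--Stokes equations with superlinear BD viscosity: the asymptotically sharp pressure threshold}
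\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Consider the three-dimensional isentropic Navier--Stokes equations with pressure $\rho^\gamma$ and Bresch--Desjardins viscosities $\mu=\rho^\alpha$, $\lambda=(\alpha-1)\rho^\alpha$. Recent work shows that arbitrarily large radial solutions remain regular for $\alpha>2$ and $2\alpha-1\le\gamma\le6\alpha-3$. We prove that regularity fails shortly beyond this range. For every $\alpha>1$ and every $\gamma\ge6\alpha+C_*\alpha^{2/3}$, where $C_*$ is an absolute constant, we construct smooth radial data with positive density and finite mass whose solution implodes at the origin in finite time. The critical pressure exponent is therefore $6\alpha+O(\alpha^{2/3})$. Near the threshold, the singularity is a viscous form of Rayleigh's cavity collapse: a front converges into a core of much lighter gas. The limiting profile contains a vacuum ball, although the solution has no vacuum. We find the profile by shooting and reach it from smooth positive data through barriers for the velocity and the specific volume.
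\end{abstract}

\tableofcontents

\section{Introduction and main theorem}
We ask how far the Bresch--Desjardins (BD) structure protects a radial compressible flow from singularities. The system is
\begin{equation}\label{NS}
\begin{cases}
\rho_t+\divg(\rho\bu)=0,\\
(\rho\bu)_t+\divg(\rho\bu\otimes\bu)+\nabla\rho^\gamma
=\divg\bigl[\tfrac12\rho^\alpha(\nabla\bu+\nabla\bu^{\mathsf T})+(\alpha-1)\rho^\alpha(\divg\bu)I\bigr]
\end{cases}
\end{equation}
in three dimensions, with $\alpha>1$. Solutions are spherically symmetric: $\rho=\rho(t,r)$ and $\bu=u(t,r)\mathbf e_r$, where $r$ is the distance to the origin. Smoothness refers to the Cartesian fields.

The entropy of Bresch--Desjardins \cite{BD} controls a gradient of the density. It underlies the global weak solutions of Li--Xin \cite{LX}, Vasseur--Yu \cite{VY} and Bresch--Vasseur--Yu \cite{BVY}. In spherical symmetry it also yields global smooth solutions for large data. For $\alpha\le1$ we refer to Chen--Zhang--Zhu \cite{CZZ}, Lei \cite{Lei}, Huang--Meng \cite{HM} and the references there. The last of these papers reaches $\frac23<\alpha\le1$, $1<\gamma\le6\alpha-3$.

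Huang--Li \cite{HL1,HL2} opened the superlinear case. They proved global regularity for $1<\alpha<11.7$ and $2\alpha-1\le\gamma<3\alpha-1$. Fan--Huang--Lei \cite[Theorem 1.1]{FHL} then showed that, for
\begin{equation}\label{FHLrange}
\alpha>2,\qquad 2\alpha-1\le\gamma\le6\alpha-3,
\end{equation}
there is a global radial strong solution, with $\bu\in L^\infty_{\rm loc}([0,\infty);H^3)$, for all radial data that are smooth near the origin and satisfy
\begin{equation}\label{class}
\begin{gathered}
0<\rho_0\in L^1\cap L^\infty,\qquad \rho_0\to0\ \ (r\to\infty),\qquad \bu_0\in H^3,\\
\nabla\log\rho_0\in L^\infty,\qquad \nabla^2\log\rho_0,\ \nabla^3\log\rho_0\in L^2 .
\end{gathered}
\end{equation}

In the other direction, Merle--Rapha\"el--Rodnianski--Szeftel \cite{MRRS} and Buckmaster--Cao-Labora--G\'omez-Serrano \cite{BCG} constructed implosions for constant viscosities. Chen--Liu--Zhu \cite{CLZ} did so for small positive viscosity exponents. These solutions follow a smooth Euler profile, and viscosity is a decaying perturbation. Vacuum can also form at a wall \cite{HL1}, or at the center when the BD relation fails \cite{Thr}. None of these results gives an interior singularity for \eqref{NS}.

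The exponent $6\alpha-3$ comes from scaling. A singularity that balances inertia, pressure and viscosity has density of order $r^{-2/(\gamma+1-2\alpha)}$. The energy and the BD entropy give $\rho\le Cr^{-1/(2\alpha-1)}$, and the two powers agree at $\gamma=6\alpha-3$. This does not imply blow-up for larger $\gamma$. Just above that value, an imploding flow must pass almost all of its energy from each scale to the next. Our main result shows that such flows exist.

\begin{theorem}[Implosion from smooth positive data]\label{main}
There is an absolute constant $C_*$ with the following property. Let
\begin{equation}\label{range}
\alpha>1,\qquad \gamma\ge6\alpha+C_*\alpha^{2/3}.
\end{equation}
Then there are $T>0$ and smooth radial data, with $\rho_0>0$ everywhere and $(\rho_0,\bu_0)=(r^{-4},0)$ for large $r$, such that \eqref{NS} has a smooth radial solution on $[0,T)\times\R^3$ with positive density, finite mass and finite energy, and
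\begin{equation}\label{rates}
\|\rho(t)\|_\infty\asymp(T-t)^{-\frac1{\gamma-\alpha}},\qquad
\|\bu(t)\|_\infty\asymp(T-t)^{-\frac{\gamma-1}{2(\gamma-\alpha)}} .
\end{equation}
Both $\rho$ and $\bu$ remain bounded outside every neighborhood of the origin. Every radial strong solution with these data, finite energy and bounded $\nabla\bu$ coincides with this one.

On any ball with the no-slip condition there is likewise a smooth radial solution with positive density that satisfies \eqref{rates}.
\end{theorem}

The data of Theorem~\ref{main} satisfy \eqref{class}. Together with \eqref{FHLrange}, the theorem determines the critical exponent to leading order.

\begin{corollary}[The critical pressure exponent]\label{cor}
For $\alpha>2$, let $\gamma_*(\alpha)$ be the infimum of those $\gamma\ge2\alpha-1$ for which some smooth radial data satisfying \eqref{class} have no global strong solution in the class of \cite{FHL}. Then
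\[
6\alpha-3\le\gamma_*(\alpha)\le6\alpha+C_*\alpha^{2/3}.
\]
In particular, $\gamma_*(\alpha)/\alpha\to6$ as $\alpha\to\infty$.
\end{corollary}

\begin{remark}
We do not decide the exponents between $6\alpha-3$ and $6\alpha+C_*\alpha^{2/3}$. We do not compute $C_*$, so for bounded $\alpha$ the theorem asserts implosion only for sufficiently large $\gamma$. The data are found by adjusting finitely many parameters, and no stability is claimed.
\end{remark}

The mechanism near the threshold is the collapse of a cavity, studied by Rayleigh \cite{Ray} for an ideal incompressible liquid and by Hunter \cite{Hun} for a compressible one. Rayleigh's flow carries all of its energy to the origin, on the length scale $(T-t)^{2/5}$. When $\alpha$ is large and $\gamma$ is close to $6\alpha$, our fluid is almost incompressible and its similarity scale is almost Rayleigh's. We construct viscous cavity profiles by shooting in a Reynolds number, with a Bernoulli function controlling the loss caused by compressibility. This covers $\gamma\le c_0\alpha^4$. For larger $\gamma$ the same criteria apply to profiles that are smooth at the center.

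A cavity profile is not admissible as initial data, so we fill the cavity with gas. This gas has vanishing relative mass. However, any fixed amount driven ahead of the front could cushion the collapse. We exclude this by a maximum principle for a combination of the velocity and the specific volume. The remaining instabilities are finite-dimensional, and we remove them by the topological method used in \cite{MRRS,BCG}.

Section~\ref{S2} introduces the similarity variables. Sections~\ref{S3} and~\ref{S4} construct the profiles, and Section~\ref{S5} treats the linearized flow. Section~\ref{S6} defines the data. Section~\ref{S7} controls the core, and Section~\ref{S8} controls the rest of the solution. Section~\ref{S9} completes the proof.

\section{Preliminaries}\label{S2}
This section collects the equations and the standard results that we use. Let $D_t=\partial_t+u\partial_r$, let $v=u+\alpha\rho^{\alpha-2}\rho_r$ be the effective velocity, and put $F=\frac\gamma\alpha\rho^{\gamma-\alpha}$. As in \cite{HL2}, radial solutions satisfy
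\begin{equation}\label{rad}
\begin{gathered}
D_t\rho=-\rho\Bigl(u_r+\frac{2u}r\Bigr),\qquad D_tv=F(u-v),\\
D_tu=\alpha\rho^{\alpha-1}\Bigl(u_{rr}+\frac{2u_r}r-\frac{2u}{r^2}\Bigr)+(v-u)\Bigl(\alpha u_r+\frac{2(\alpha-1)u}r-F\Bigr).
\end{gathered}
\end{equation}
Given the first equation, the other two are equivalent. The enclosed mass $m=\int_0^r\rho r^2\dd r$ labels the particles.

We always assume $\gamma\ge6\alpha$, and we set
\[
\beta=\frac2{\gamma+1-2\alpha},\qquad \kappa=(\alpha-1)\beta,\qquad \Lambda=2+\kappa=(\gamma-\alpha)\beta,\qquad q=\frac{\gamma-\alpha}{\alpha-1}.
\]
Then $\frac2{\gamma-1}\le\beta\le\frac3\gamma$, $\alpha\beta\le\frac12$ and $q>5$. With $s=T-t=e^{-\Lambda\sigma}$, define
\[
\varrho=e^{-\beta\sigma}\rho,\qquad w=-\Lambda s\frac ur,\qquad z=-\Lambda s\frac vr,\qquad f=\Lambda sF,\qquad \nu=\Lambda s\frac{\alpha\rho^{\alpha-1}}{r^2},
\]
\[
y=1-w,\qquad D=w-z=\Lambda s\,r\,\partial_m\rho^\alpha,\qquad G=r\partial_r\log\rho=\frac D\nu .
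\]
A dot denotes $\Lambda sD_t$, the derivative in $\sigma$ at fixed $m$. Put $\cP\phi=\dot\phi-\cA\phi$, where
\[
\cA=\nu\bigl[(r\partial_r)^2+3r\partial_r\bigr]+\alpha D\,r\partial_r
=\Lambda s\,\alpha r^{-2}\partial_m\bigl(\rho^{\alpha+1}r^6\partial_m\bigr).
\]
The principal part of $\cA$ is a positive multiple of the radial Laplacian of $\R^5$. First-contact arguments are therefore valid at the center. Equations \eqref{rad} become
\begin{equation}\label{pde}
\begin{gathered}
(\log r)^{\displaystyle\cdot}=-w,\qquad (\log\rho)^{\displaystyle\cdot}=3w+r\partial_rw,\qquad \dot z=fD-(\Lambda-w)z,\\
\cP w=-(\Lambda-w)w+D\bigl((3\alpha-2)w+f\bigr).
\end{gathered}
\end{equation}
Let $\tau=1/\rho$ and $V=\Lambda sv_r$. Since $\Lambda s\divg\bv=V-2z$ and $3D+r\partial_rD=-\tau^{-1}\cA\tau-2D$,
\begin{equation}\label{tau}
\cP\tau=\tau(2D-2z+V).
\end{equation}
We also use the effective pressure of Burtea--Haspot \cite{BH}, in the radial form derived in \cite[Section 4]{HL2}. In our variables it is $Y=\tau\bigl(V+\frac f{\gamma-\alpha-1}\bigr)$, and
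\begin{equation}\label{Y}
\dot Y+(\Lambda+f+2w)Y=\tau f\Bigl[\frac{f+2(\gamma-\alpha)w}{\gamma-\alpha-1}-(\gamma-\alpha)\frac{D^2}\nu\Bigr].
\end{equation}

\begin{proposition}[Local theory on a ball]\label{local}
Consider smooth radial data on a ball, with $\rho_0>0$ and with $\nabla\rho_0=\bu_0=0$ near the boundary. The no-slip problem has a unique local smooth radial solution, which depends continuously on the data. It continues as long as $\rho$, $1/\rho$, $u$ and $v$ are bounded. These bounds and the data control all derivatives, also locally in space.
\end{proposition}
\begin{proof}
Local well-posedness away from vacuum is classical; see \cite[Section 3]{HL1}. The stated bounds make $\rho$ Lipschitz in space, and hence H\"older in time by the continuity equation. The curl-free field $\bu$ solves a system with principal part $\partial_t-\alpha\rho^{\alpha-1}\Delta$ and bounded lower-order coefficients. The parabolic $L^p$ estimates \cite{Lie} make $\nabla\bu$ H\"older continuous. The transport equation for $\bv$ transfers this regularity to $\bv$, and thus to $\nabla\rho$. Schauder estimates then improve $\bu$, and we iterate.
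\end{proof}

We quote two further results. The first is the Krylov--Safonov estimate \cite[Chapter VII]{Lie}. For a uniformly parabolic equation with bounded coefficients, it bounds an interior H\"older norm of the solution by the suprema of the solution and of the source. It holds up to the initial time if one adds the Lipschitz norm of the data. The second follows from \cite[Proposition IV.2.12 and Theorem V.3.1]{EN}.

\begin{theorem}[Finite-dimensional splitting]\label{split}
Let $L$ generate a strongly continuous semigroup on a real Hilbert space $\cH$. Suppose that $\langle(L-\mathcal K)U,U\rangle\le-c\|U\|^2$ for some $c>0$ and some bounded operator $\mathcal K$ of finite rank. Then $\cH=\cH_u\oplus\cH_s$, with invariant projections $\Pi_u,\Pi_s$ and $\dim\cH_u<\infty$. For every small $b>0$, one has $\|e^{\sigma L}\Pi_s\|\le Ce^{-2b\sigma}$, and $\cH_u$ carries an inner product for which $(Lp,p)\ge-\frac b2|p|^2$.
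\end{theorem}

\section{The profile equations and three types of orbits}\label{S3}
Here we classify self-similar flows and give a criterion for each side of a shooting argument. A flow is self-similar if $\varrho,w,z$ depend only on $x=\log\xi$, where $\xi=re^\sigma/R_0$ and $R_0$ is a constant. With $'=\mathrm d/\mathrm dx$, the equations are
\begin{equation}\label{ode}
w'=yG+\beta-3w,\quad yz'=fD-(\Lambda-w)z,\quad f'=(\gamma-\alpha)Gf,\quad \nu'=(\alpha-1)D-2\nu .
\end{equation}
Conversely, a solution with $f,\nu>0$ gives a flow with $(\log\varrho)'=G$. The constant $R_0$ and the normalization of $\varrho$ are fixed by the definitions of $f$ and $\nu$. In particular,
\begin{equation}\label{second}
yw'=\nu(w''+3w')+\alpha Dw'-(\Lambda-w)w+D\bigl((3\alpha-2)w+f\bigr).
\end{equation}
The system is autonomous, so we may put $\xi=1$ at any point. Define
\[
\Psi=\frac{\xi^2\nu}{\alpha-1},\qquad H=\frac{\xi^2\nu f}{\gamma-1},\qquad B=H-\xi^2\Bigl(yz+\frac{w^2}2\Bigr).
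\]
The first two are constant multiples of $\varrho^{\alpha-1}$ and $\varrho^{\gamma-1}$, and $B$ is a Bernoulli function. Direct differentiation gives $\Psi'=\xi^2D$, $H'=f\Psi'$ and
\begin{gather}
(\xi^3w)'=\xi^3(yG+\beta),\qquad (\varrho\xi^3y)'=(3-\beta)\varrho\xi^3,\label{I1}\\
y(\xi^2z)'=H'-(\kappa+w)\xi^2z,\label{I2}\\
(H-\xi^2yz)'=\xi^2z(\alpha\beta-2w+yG),\label{I3}\\
B'=\xi^2\bigl[\kappa z+(2w-\beta)D-yDG\bigr].\label{I4}
\end{gather}
With $Q(w)=\beta y-w(1-\kappa-2w)$, we also have
\begin{gather}
yD'=\Bigl(\frac{y^2}\nu-f-\Lambda+w\Bigr)D+Q(w),\label{Deq}\\
\nu yG'=G\bigl[y^2-\nu(f+\kappa+w)\bigr]-(\alpha-1)\nu yG^2+Q(w).\label{Geq}
\end{gather}
Unmarked integrals are taken with respect to $x$.

\step{Convention}
To obtain a profile under \eqref{range}, it suffices to take any sequence of exponents with $(\gamma-6\alpha)/\alpha^{2/3}\to\infty$ and to find a profile for infinitely many of its terms. In this section and the next, limits and $o(1)$ refer to such a sequence, and finitely many terms may be discarded. Constants are absolute, except in Proposition~\ref{profile}. We have $\beta\to0$. Evaluating $Q$ at $\beta/3$, $3\beta$ and $1/2$ shows that its roots satisfy
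\[
\beta/3<w_-<3\beta<w_+<1/2 .
\]

\step{Two families of orbits}
Put $j=y/\nu$ and $\mathrm d\theta=\mathrm dx/y$. Then \eqref{ode} becomes the polynomial system
\begin{align*}
y_\theta&=y(3-\beta-3y-jD),& z_\theta&=fD-(1+\kappa+y)z,\\
f_\theta&=(\gamma-\alpha)jDf,& j_\theta&=j(3-\beta-y-\alpha jD).
\end{align*}
The equilibrium $y=z=f=0$, $j=(3-\beta)/\alpha$ is hyperbolic. Its unstable manifold is a graph over the $(y,f)$ plane. We call the orbits on it with $y,f>0$ \emph{cavity orbits}. They start at a front, which we place at $\xi=1$; there $w=1$ and $z=\Psi=H=0$. We parametrize them by a small arc joining the two coordinate axes. Along the arc, the constant $K=H/\Psi^{q+1}$ varies continuously from $0$ to $\infty$.

For each $f_0\in(0,1)$ there is also the equilibrium $j=0$, $w=\beta/3$, $f=f_0$, $z=f_0w/(f_0+\Lambda-w)$. Its only positive eigenvalue is $2y$. We call the branch $j>0$ of its unstable curve a \emph{filled orbit}. It depends continuously on $f_0$. Since $\xi^2$ is an analytic coordinate on the curve, the flow is smooth at the center.

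On both families, $y>0$ by \eqref{I1}, and $D>0$ initially. We call the first zero $x_1$ of $D$ the \emph{ridge} and mark values there by the subscript $1$. The \emph{rising part} precedes the ridge. On it, $0<z<w<1$ and $-2\nu\le\nu'\le\alpha$, so the orbit cannot end there. The \emph{falling part} runs from the ridge to the next zero of $D$, if there is one. A ridge is \emph{regular} if $w_1>3\beta$. After a regular ridge, $w'\le\beta-3w$ gives
\begin{equation}\label{fall}
w\le\min\{w_1,\ \beta/3+w_1(\xi_1/\xi)^3\}\quad\text{on the falling part}.
\end{equation}

\begin{lemma}[Trichotomy]\label{tri}
Having a regular ridge is an open condition in each family. An orbit with a regular ridge is of exactly one of the following types:
\begin{itemize}
\item[\rm(A)] $D$ has a second zero;
\item[\rm(B)] $D$ stays negative and $\varrho\to0$ at a finite $x$;
\item[\rm(C)] the orbit is global and $D<0$ for all $x>x_1$.
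\end{itemize}
Types \textup{A} and \textup{B} are open. An orbit is of type \textup{B} if and only if, somewhere on its falling part,
\begin{equation}\label{trap}
G<-4,\qquad \nu(f+1)<1/8 .
\end{equation}
\end{lemma}
\begin{proof}
At a zero of $D$ we have $yD'=Q(w)$. If $Q(w)=0$ as well, then $yD''=Q'(w)(\beta-3w)$. This is negative at $w_+$ and positive at $w_-$. Hence a regular ridge has $w_-<w_1<w_+$ and is a simple zero. By \eqref{fall}, a second zero has $w<w_-$ and is also simple. This proves the first two openness claims.

If $\varrho$ stays bounded below on a bounded falling part, then $y$ is bounded by \eqref{I1}, and $z$ solves a linear equation with bounded coefficients. The orbit then continues. So it can end only through $\varrho\to0$, and in that case \eqref{trap} holds at some point.

Conversely, $y\ge\frac12$ on the falling part, which gives $Q(w)\le2y^2$. Under \eqref{trap}, equation \eqref{Geq} yields $G'\le-(\alpha-1)G^2$, while $\nu$ and $f$ decrease. Thus \eqref{trap} persists and the orbit ends. Finally, \eqref{trap} is an open condition.
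\end{proof}

The next two lemmas decide whether an orbit is of type B from its state at the ridge.

\begin{lemma}[A Bernoulli deficit forces type B]\label{typeB}
Put $\xi=1$ at a regular ridge. Suppose that
\[
B_1+\kappa w_1\le-\eta,\qquad 0<\eta\le w_1^2,\qquad \beta w_1^2/\eta^3\to0,\qquad \nu_1\to0 .
\]
Then the orbit is of type \textup{B}.
\end{lemma}
\begin{proof}
Put $\xi_2=8w_1/\eta$, so that $\beta\xi_2^2=o(\eta)$. Follow the falling part while $z\ge0$ and $\xi\le e\xi_2$. There $y(z'+z)=fD-(1+\kappa)z\le0$, so $z\le1$.

Let $B^*=B$ where $w\ge0$, and let $B^*=H-\xi^2z$ where $w\le0$. In the second case $(B^*)'=\xi^2[\kappa z-w(z'+z)]\le\kappa\xi^2z$. With \eqref{I4}, both cases give
\[
(B^*)'\le\kappa\xi^2\max(w,0)+\kappa|\Psi'|+\beta\xi^2 .
\]
By \eqref{fall} and $\kappa\Psi_1=\beta\nu_1$, we obtain $B^*\le-\eta+C\beta\xi_2^2\le-\eta/2$. Since $B^*\ge-\xi^2z$, this gives $\xi^2z\ge\eta/2$, and hence $z>3\beta$. Neither $z$ nor $D$ can therefore vanish in this range. We may assume that the orbit reaches $e\xi_2$.

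For $\xi_2\le\xi\le e\xi_2$, \eqref{fall} gives $\xi^2w\le\eta/4$. As $\xi^2\nu\le\nu_1$, it follows that
\[
G\le-\frac\eta{4\nu_1},\qquad w'+3w\le-\frac\eta{10\nu_1}.
\]
At $\xi=e\xi_2$ we thus have $w\le-c\eta/\nu_1$ and $G\le w/\nu\le-c\eta\xi_2^2/\nu_1^2\to-\infty$. Moreover $H_1\le w_1$ and $\gamma\eta\ge(\gamma w_1)^{2/3}\ge1$. Hence, at the same point,
\[
\nu f\le\gamma w_1\exp\bigl(-(\gamma-1)\eta/(4\nu_1)\bigr)\to0 .
\]
This proves \eqref{trap}.
\end{proof}

\begin{lemma}[A weak ridge excludes type B]\label{notB}
Put $\xi=1$ at a regular ridge. If $w_1\le\frac1{10}\beta^{1/4}$ and $y_1z_1-H_1\le\frac1{10}w_1^{2/3}\beta^{1/3}$, then the orbit is not of type \textup{B}.
\end{lemma}
\begin{proof}
It suffices to show that $G>-\frac23\beta$ on the falling part. Up to a first contact, \eqref{I1} and \eqref{I2} give $z\ge w\ge w_1\xi^{-3}$ and $\xi^2z\le w_1$. Since $\alpha\beta+yG\ge0$, \eqref{I3} and \eqref{fall} yield
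\[
H-\xi^2yz\ge-\tfrac1{10}w_1^{2/3}\beta^{1/3}-\tfrac23w_1^2-\tfrac23\beta w_1x .
\]
At the contact, use \eqref{Geq} with $Q\ge\beta y-w$ and $\beta\nu f\ge2\xi^{-2}H$. This gives
\[
\nu yG'\ge\tfrac13\beta y+\tfrac43\xi^{-2}H-w
\ge\tfrac18\beta+\tfrac14w_1\xi^{-3}-\tfrac15w_1^{2/3}\beta^{1/3}\xi^{-2}.
\]
By the weighted arithmetic--geometric mean inequality, the first two terms on the right sum to at least $\frac38w_1^{2/3}\beta^{1/3}\xi^{-2}$. Thus $G'>0$, which is impossible at a first contact.
\end{proof}

\begin{lemma}[A nearly incompressible orbit has a ridge]\label{ridge}
The rising part cannot contain the interval $3\le\xi\le10$ if, on that interval, $\xi^3w=(1+o(1))w_0$ and $\int\xi^2D=o(w_0)$ for some $0<w_0\le1$.
\end{lemma}
\begin{proof}
Otherwise $\xi^2z\ge(1-o(1))w_0/\xi$ at some point with $3\le\xi\le4$. By \eqref{I2}, $\xi^2z$ then decays no faster than $\xi^{-3/5}$. But $\xi^2w$ decays like $\xi^{-1}$, so $z>w$ at $\xi=10$.
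\end{proof}

\section{Existence of self-similar profiles}\label{S4}
We now find an orbit of type C. By Lemma~\ref{tri}, it is enough to find an interval of orbits with regular ridges, one of type B and one not of type B.

\begin{proposition}[Cavity orbits]\label{cav}
There is $c_0>0$ such that, if $\gamma\le c_0\alpha^4$ along the sequence, some cavity orbit is of type \textup{C}.
\end{proposition}
\begin{proof}
Here $\alpha\to\infty$. The number $\eta_0=\frac12-\kappa$ is at least $(\gamma-6\alpha)/(2\gamma)$. Our assumption on the sequence therefore gives
\begin{equation}\label{eta0}
\beta/\eta_0^3\to0,\qquad \alpha\eta_0\to\infty .
\end{equation}

\step{The rising part}
We claim that, on the rising part of every cavity orbit,
\begin{equation}\label{rise}
\Psi+H\le C,\qquad 0\le w-\xi^{-3}\le C_0/\alpha\qquad(\xi\le\alpha^{1/3}),
\end{equation}
with $C_0\ge2$. The lower bound follows from \eqref{I1}. Put
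\[
M=\int_0^x\varrho\xi^3=\frac{\varrho\xi^3y}{3-\beta},\qquad J=\int_0^M\frac z\xi\dd M .
\]
Identity \eqref{I3} gives $\bigl(\frac{\gamma-1}\gamma\varrho H-\varrho\xi^2yz\bigr)'=\varrho\xi^2z(\alpha\beta-2w)$. Hence $MJ_M\le\varrho H+\frac34J$. The function $\varrho H$ increases, and $J\le M$. Integrating from $\delta M$ to $M$, we find
\[
J\le\delta^{1/4}M+2\delta^{-3/4}\varrho H .
\]
For $\xi\le2$ we have $w/\xi\ge\frac1{16}$, so $M/16-J\le\int\varrho\Psi'\le\varrho\Psi$. A small choice of $\delta$ now gives $y\le C(\Psi+H)$ for $\xi\le2$.

Suppose that $w\le\xi^{-3}+\alpha^{-2/3}$ up to the point considered. Then the bound for $y$ extends past $\xi=2$, because $y\ge\frac12$ there and $\Psi+H$ increases. Therefore
\[
\int yG\le C\Bigl(\frac\Psi{\alpha-1}+\frac H{\gamma-1}\Bigr).
\]
Also $\Psi\le\int\xi^2w\le2$, and $H\le3+2\int yG$ by \eqref{I3}. Thus $\Psi+H\le C$ and $\int yG\le C/\alpha$. By \eqref{I1}, this improves the assumed bound and proves \eqref{rise}.

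Put $\xi_*=(\alpha/C_0)^{1/3}$. On the rising part with $\xi\le\xi_*$, we have $3\beta<w\le2\xi^{-3}$. Every ridge in this range is regular. Since $z_\theta\le f-z$ and $f$ increases, we also have $z\le f$ on the rising part.

\step{An orbit of type B}
Choose $K$ so large that the bound $H\le C$ forces $\Psi\le\alpha^{-2}$. Lemma~\ref{ridge} gives a ridge with $\xi_1\le10$, and $\nu_1\le1/\alpha$. At the front $B=-\frac12$, so \eqref{I4} and \eqref{rise} give
\[
B_1+\kappa\xi_1^2w_1\le-\tfrac12+\kappa\int_0^{x_1}\xi^2w+\kappa\xi_1^2w_1+2\Psi_1\le-\eta_0+C/\alpha .
\]
Renormalize $\xi$ at the ridge. By \eqref{eta0}, Lemma~\ref{typeB} applies with $\eta=c\eta_0$.

\step{A distant ridge}
For small $K$, the bound $z\le f=(q+1)K\Psi^q$ shows that there is no ridge with $\xi\le\xi_*$. Move along the arc from the orbit just found towards $K=0$. The ridge remains regular up to the first orbit with $\xi_1=\xi_*$. We show that this orbit is not of type B.

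Integrating \eqref{I2} backwards from the ridge gives
\begin{equation}\label{zback}
\xi^2z\le C\xi_1^{-1}(\xi_1/\xi)^\kappa\qquad(2\le\xi\le\xi_1).
\end{equation}
Since $\Psi'\ge\xi^{-1}-\xi^2z$, it follows that $\Psi\ge\frac14$ for $8\le\xi\le\xi_1$.

Suppose first that $\gamma\le\alpha^{5/4}$. Follow the falling part while $\xi\le\alpha$, $\Psi\ge\frac18$ and $w\ge0$. By \eqref{I2}, $\xi^2|D|\le\xi^2z\le2/\xi_1$. Thus $|G|\le C\alpha^{-4/3}\le\beta/4$, which gives $w\ge\beta/4$. Also $\Psi\ge\frac14-2\xi_1^{-1}\log\alpha$. The side conditions on $\Psi$ and $w$ therefore persist. At $\xi=\alpha$ we would have $z\le\alpha^{-2}<w$. So the orbit is of type A.

Suppose next that $\gamma\ge\alpha^{5/4}$. Then $q\ge c\gamma^{1/5}$, and \eqref{zback} becomes $\xi^2z\le C/\xi_1$. Let $\xi_0=\min(q^{4/5},c'\xi_1)$ with $c'$ small. Between $\xi_0$ and $2\xi_0$, the function $\Psi$ increases by at least $1/(4\xi_0)$. Since $\Psi+H\le C$, we obtain
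\[
z\le f(\xi_0)\le Cq\,(1+c/\xi_0)^{-q}\le\gamma^{-2}\qquad(\xi\le\xi_0).
\]
Consequently, by \eqref{I3},
\[
\xi_1^2y_1z_1-H_1\le2\int_0^{x_1}\xi^2zw\le C\gamma^{-2}+C\alpha^{-1/3}q^{-12/5}+C\alpha^{-4/3}.
\]
Here $\beta\asymp(q\alpha)^{-1}$ and $\beta\ge2/(c_0\alpha^4)$. If $c_0$ is small, the right side is at most $\frac1{10}\beta^{1/3}$, and $w_1\le2C_0/\alpha\le\frac1{10}\beta^{1/4}$. Since $\xi_1^{-2}\le w_1^{2/3}$, Lemma~\ref{notB} applies.
\end{proof}

\begin{proposition}[Filled orbits]\label{fil}
If $\gamma>c_0\alpha^4$ along the sequence, some filled orbit is of type \textup{C}.
\end{proposition}
\begin{proof}
Now $\alpha\le C\gamma^{1/4}$. Put $w^*=\gamma^{-1/4}\log\log\log\gamma$ and $\nu_0=4/\log\gamma$.

\step{The initial phase}
Near the center $w'>0$, by \eqref{I1}. Consider the maximal initial interval on which $f<1$, $w<w^*$ and $w'>0$. There $z\le w/2$, because $z'<0$ at any contact.

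As long as $\nu\ge\nu_0$ and $\alpha w\le\nu$, we have $\nu'\le-\nu$ and $(\log w)'\le1/\nu$. Hence $w\le\beta e^{1/\nu}\le3\gamma^{-3/4}$, and the condition $\alpha w\le\nu$ persists. In this range \eqref{second} gives $w''>0$ at a zero of $w'$, so $w'$ has no first zero.

After $\nu$ reaches $\nu_0$, and as long as $\nu\le\frac1{20}$, we have $w'\ge\frac23yG\ge w/(4\nu)$. Thus $\log\varrho$ increases by at most $2w^*$, and $\nu\le\nu_0e^{2\alpha w^*}\to0$. Moreover $(1/\nu)'\le2/\nu\le8(\log w)'$, so $\nu\ge c/\log\gamma$.

The initial phase therefore ends at a finite point $x_a$ where $f=1$ or $w=w^*$. This point depends continuously on $f_0$. The total increase of $\log\varrho$ is bounded independently of $f_0$, so $w(x_a)=w^*$ for small $f_0$. As $f_0\to1$, that increase tends to zero and $w(x_a)\to\beta/3$. There is thus a closed interval of parameters on which $f(x_a)=1$ and $w_a=w(x_a)$ ranges over exactly $[\gamma^{-1/2},w^*]$. On it, $c/\log\gamma\le\nu_a\to0$.

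\step{The ridge}
Put $\xi=1$ at $x_a$, and consider the rising part with $1\le\xi\le10$. The first equation of \eqref{ode} bounds $\int yG$, and then \eqref{I3} gives $H\le C$. Since $H_a=\nu_a/(\gamma-1)$, we get $\int G\le C\gamma^{-1}\log\gamma=o(w_a)$ and $\xi^2\nu\le2\nu_a$. Hence $\int\xi^2D=o(w_a)$ and $\xi^3w=(1+o(1))w_a$. Lemma~\ref{ridge} gives a regular ridge with $\xi_1\le10$, $w_1\asymp w_a$ and $\nu_1\to0$.

If $w_a=w^*$, then \eqref{I4} gives
\[
B_1+\kappa\xi_1^2w_1\le H_a-\tfrac12w_a^2+C\kappa w_a+o(w_a^2)\le-\tfrac14w_a^2 .
\]
Since $\beta/w_a^4\to0$, Lemma~\ref{typeB} applies with $\eta=cw_1^2$. If $w_a=\gamma^{-1/2}$, then $z<w\le2w_a$ on the whole rising part. Integrating \eqref{I3} from the center gives $\xi_1^2y_1z_1-H_1\le Cw_1^2$, and Lemma~\ref{notB} applies.
\end{proof}

\begin{proposition}[The profile]\label{profile}
If $C_*$ is large, then under \eqref{range} there is a global solution of \eqref{ode} with $y>0$ such that, for $x\ge1$,
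\begin{equation}\label{far}
\varrho\asymp e^{-\beta x},\qquad \nu\asymp f\asymp e^{-\Lambda x},\qquad |z|+|w|+|w'|+|w''|\le Ce^{-\Lambda x}.
\end{equation}
Either it is filled, or it is a cavity orbit with $\alpha\ge10$ and, as $x\downarrow0$,
\begin{equation}\label{front}
\nu\sim(\alpha-1)x,\qquad cx\le y\le3x,\qquad f+|z|+x|z'|\le Cx^5,\qquad |w'|+\nu|w''|\le C .
\end{equation}
\end{proposition}
\begin{proof}
Take an orbit of type C. Since $\nu\le Ce^{-2x}$ and \eqref{trap} never holds, $G$ is bounded for large $x$, and $D=O(e^{-2x})$. The equation $z'=-(1+\frac{1+\kappa}y)z+fD/y$ gives first $z,w\to0$ and then $z,w=O(e^{-2x})$. Now $G=-(\log y)'-\beta+O(|w|)$, which gives the behavior of $\varrho$, $\nu$ and $f$. Returning to the equation for $z$, we find $z,w=O(e^{-\Lambda x})$.

By \eqref{second}, the bounded function $\phi=w'+\Lambda w$ satisfies
\[
\nu\phi'=\bigl(1+O(e^{-\Lambda x})\bigr)\phi+O(e^{-2\Lambda x}).
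\]
Integration from infinity gives $\phi,\nu\phi'=O(e^{-2\Lambda x})$. This proves \eqref{far}. The bounds \eqref{front} follow from the limit of $j$ at the front, from $0<z\le f=O(x^q)$, and from \eqref{ode} and \eqref{second}.
\end{proof}

\section{The linearized flow}\label{S5}
The goal of this section is to show that the profile has only finitely many unstable directions. From now on, the exponents and the profile are fixed, constants may depend on them, and the profile carries a bar.

We compare particles with the same mass label. Let $\bar r(t,m)$ be the radius of a particle in the reference flow. We use $\xi=e^x=\bar re^\sigma/R_0$ as coordinate, so a dot means $\partial_\sigma+\bar y\partial_x$. Put
\[
\zeta=\log\frac r{\bar r},\qquad \chi=\log\frac\rho{\bar\rho},\qquad \tilde w=w-\bar w,\qquad \tilde z=z-\bar z,\qquad \omega=\tilde z+(\bar f+\bar z)\zeta .
\]
The mass-coordinate formulas of Section~\ref{S2} give the exact relations
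\begin{gather}
\dot\zeta=-\tilde w,\qquad 1+\zeta_x=e^{-\chi-3\zeta},\qquad \bar\nu\chi_x=e^{-\zeta-\alpha\chi}D-\bar D,\qquad f=\bar fe^{(\gamma-\alpha)\chi},\label{exact}\\
\cA=e^{(\alpha+1)\chi+4\zeta}\bigl[\bar\cA+\bar\nu\bigl((\alpha+1)\chi_x+6\zeta_x\bigr)\partial_x\bigr],\label{Aexact}\\
\dot{\tilde z}+(\Lambda-w+f)\tilde z=(f+\bar z)\tilde w+(f-\bar f)\bar D.\label{zexact}
\end{gather}
To first order, $\chi=-\zeta_x-3\zeta$ and $\tilde w-\tilde z=-\bar\cA\zeta-(3\alpha-1)\bar D\zeta$. The definition of $\omega$ removes $\tilde w$ from \eqref{zexact}. The linearized system $\partial_\sigma(\zeta,\omega)=L(\zeta,\omega)$ is therefore
\begin{equation}\label{lin}
\dot\zeta=\bar\cA\zeta+a_0\zeta-\omega,\qquad \dot\omega=-(\Lambda-\bar w+\bar f)\omega+a_1\zeta_x+a_2\zeta,
\end{equation}
where
\begin{gather*}
a_0=(3\alpha-1)\bar D+\bar f+\bar z,\qquad a_1=-(\gamma-\alpha)\bar f\bar D,\\
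a_2=3a_1+(\Lambda-\bar w+\bar f)(\bar f+\bar z)+\bar y(\bar f+\bar z)' .
\end{gather*}
These coefficients are bounded. At infinity, $a_0,a_2=O(e^{-\Lambda x})$ and $a_1=O(e^{-2\Lambda x})$. At a front, $a_1,a_2=O(x^5)$.

Let $\cH=L^2(\varpi_1\dd x)\times L^2(\varpi_2\dd x)$, on $x>0$ for a cavity profile and on $\R$ for a filled one, where
\[
\varpi_1=\frac{\bar\varrho\,\xi^5}{1+\xi^7},\qquad \varpi_2=\Bigl(\frac{\bar\varrho}{\bar y}\Bigr)^{1/2}\frac{\xi^3}{1+\xi^3}.
\]
Put $\cD=\int\bar\nu\zeta_x^2\varpi_1$. The domain of $L$ consists of the $U=(\zeta,\omega)\in\cH$ with $\cD<\infty$ and $LU\in\cH$.

\begin{proposition}[Dissipativity modulo finite rank]\label{linear}
For an equivalent norm on $\cH$, the operator $L$ satisfies the hypotheses of Theorem~\ref{split}.
\end{proposition}
\begin{proof}
Let $k=1/x$ in the cavity case and $k=\xi^{-2}$ in the filled case. Hardy's inequality gives
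\begin{equation}\label{hardy}
\int_{x\le1}k\zeta^2\varpi_1\le C(\cD+\|\zeta\|^2).
\end{equation}
Hence $\|a_1\zeta_x+a_2\zeta\|^2_{L^2(\varpi_2)}\le C(\cD+\|\zeta\|^2)$.

Suppose first that $U$ has compact support. We have
\[
\bar\cA=\varpi_1^{-1}\partial_x(\bar\nu\varpi_1\partial_x)+\frac{7\bar\nu\xi^7}{1+\xi^7}\partial_x .
\]
By \eqref{I1}, $(\bar y\varpi_1)'/\varpi_1$ is bounded and tends to $-2-\beta$ at infinity, while $(\bar y\varpi_2)'/\varpi_2\le\frac32(1+\bar y)$. Also $\Lambda-\bar w\ge1+\bar y$. Testing the two components of $LU$ therefore gives at most
\[
-\tfrac34\cD+\int a_3\zeta^2\varpi_1+\int|\omega\zeta|\varpi_1
\qquad\text{and}\qquad
-\tfrac14\|\omega\|^2+C\|\omega\|(\cD+\|\zeta\|^2)^{1/2},
\]
where $a_3$ is bounded and tends to $-1-\beta/2$ at infinity. The ratio $\varpi_1/\varpi_2$ is bounded and tends to zero at infinity. Use the norm $\|U\|^2=\|\zeta\|^2+a\|\omega\|^2$ with $a$ small. For some $X_1$ we obtain
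\begin{equation}\label{garding}
\langle LU,U\rangle\le-\tfrac18\|U\|^2-\tfrac12\cD+C\int_{x\le X_1}\zeta^2\varpi_1 .
\end{equation}

This extends to the whole domain by cutoffs $\phi$. We use dilated cutoffs at a front and translated cutoffs at $x=\pm\infty$. The factors $\bar y\phi'$ are bounded, and $\int\bar\nu\phi'^2\zeta^2\varpi_1\to0$ by \eqref{hardy} and \eqref{far}.

For large $\lambda_0$, the form of $\lambda_0-L$ is coercive on test functions for the norm $(\cD+\|U\|^2)^{1/2}$. Lions' form of the Lax--Milgram theorem \cite[Theorem III.2.1]{Sho} shows that $\lambda_0-L$ is onto. Hence $L$ generates a semigroup, by the Lumer--Phillips theorem. Finally, \eqref{hardy} and Rellich's theorem make the last term of \eqref{garding} compact relative to $\cD+\|\zeta\|^2$. It is therefore at most $\frac12\cD+\frac1{16}\|\zeta\|^2$ plus a bounded quadratic form of finite rank.
\end{proof}

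Fix a small $b>0$ as in Theorem~\ref{split}. By density, there is a linear map $\mathcal J$ from $\cH_u$ to smooth compactly supported pairs such that $\Pi_u\mathcal J$ is the identity.

\section{The initial data and the bootstrap}\label{S6}
We construct the solution on a ball of large radius $R$, with bounds independent of $R$. Let $T=e^{-\Lambda\sigma_0}$. Constants $\delta_0,\delta_1,X,x_0,A$ will be chosen in this order, with $\delta_0,\delta_1,x_0$ small and $X,A$ large. The functions $\mathcal Jp$ are supported in $x<X$, and in $x>x_0$ in the cavity case. We choose $\sigma_0$ last. From here on, $o(1)$ refers to $\sigma_0\to\infty$, uniformly in $\sigma\ge\sigma_0$ and in $R$.

\step{The reference flow}
Let $r^s(t,m)$ be the particle radius in the self-similar flow. Choose a smooth continuation $\rho^0$ of its initial density beyond $m=2$. We require $\rho^0=r^{-4}$ for $C\le r\le R/2$ and $\rho^0$ constant near $r=R$. For all $m\ge2$ we require $\rho^0\asymp r^{-4}$ and $|r\partial_r\log\rho^0|\le C$. Let $r^0(m)$ be the corresponding radius, and put
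\[
\bar r(t,m)=r^0(m)+\phi(m)\bigl(r^s(t,m)-r^s(0,m)\bigr),
\]
where $\phi=1$ for $m\le1$ and $\phi=0$ for $m\ge2$. Define $\bar\rho=1/(\bar r^2\bar r_m)$ and $\bar u=\bar r_t$, and define the other barred quantities from these.

By \eqref{far} and \eqref{rad}, $\bar r_m\asymp1$ on $1\le m\le2$, and $\bar r_{mm}$, $\bar r_{tt}$ and $\bar r_{tmm}$ are bounded there. Introduce the weight
\[
E=(1+\xi)^{-\Lambda}(1+\bar r)^{-n},\qquad n=4\alpha-2-\Lambda>0 .
\]
For $x\ge1$ we then have
\begin{equation}\label{ref}
\bar\nu\asymp E,\qquad \bar f+|\bar z|+|\bar w|+|\bar w_x|+|\bar w_{xx}|\le CE .
\end{equation}
The reference flow is exact for $m\le1$. For $m\ge1$, the equations for $\bar w$ and $\bar z$, and hence \eqref{zexact}, hold with an error $O(E^2)$. Relations \eqref{exact} and \eqref{Aexact} remain exact.

\step{The data}
Put $\eps(\sigma)=e^{-b(\sigma+\sigma_0)}$. For $p\in\cH_u$ with $|p|\le\eps(\sigma_0)$, prescribe $(\zeta,\omega)=\mathcal Jp$ at time $\sigma_0$. This determines $r$ and $v$, and hence $\rho$ and $u$. In the filled case these are our data.

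In the cavity case, put
\[
x_c=e^{-\beta\sigma/2},\qquad x_d=x_c^{1/2},\qquad \vartheta=\frac1{2(\alpha-1)},
\]
and take $b\le\beta\vartheta/8$. Then $(x_c/x)^\vartheta\le\eps$ for $x\ge x_d$. We fill the cavity as follows. In this paragraph $\sigma=\sigma_0$, and $x$ denotes $\log(re^{\sigma_0}/R_0)$. Let $\Psi_*\asymp e^{-\kappa\sigma_0}$ be the value of $\Psi$ that corresponds to $\rho=1$. Choose a smooth $\Theta$ with $0\le\Theta'\le1$, equal to $\Psi_*$ on $[0,\Psi_*/2]$ and to the identity on $[2\Psi_*,\infty)$. Extend $\bar\Psi$ by zero to $x<0$. For $x\le x_c$, set
\[
\Psi=\Theta\bigl(\bar\Psi-\iota x_c\phi_1(x/x_c)\bigr),\qquad z=\phi_2(x/x_c)\bar z,\qquad w=z+e^{-2x}\Psi_x .
\]
Here $\phi_1\ge0$ is a bump supported in $(\frac12,1)$, and $\phi_2$ increases from $0$ to $1$ on $[\frac12,1]$. In rescaled units, $\Theta$ adds mass $O(e^{-\beta\sigma_0})$, while the bump removes mass of order $\iota x_c^{\alpha/(\alpha-1)}$. Some $\iota=o(1)$ makes these equal. The mass labels for $x\ge x_c$ are then unchanged, and the data are smooth with positive density.

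\step{The two norms}
Define
\[
W=|\zeta|+|\chi|+\frac{|\tilde w|+|\tilde z|}E,\qquad
g=\eps\Bigl(\frac{1+\xi}{1+\bar r}\Bigr)^b+\Bigl(\frac{x_c}x\Bigr)^\vartheta,\qquad
N=\sup_{\sigma_0\le\sigma\le\sigma_1,\ x\ge x_c}\frac Wg .
\]
In the filled case, omit the last term of $g$ and the restriction $x\ge x_c$. The first term of $g$ is $O(e^{-b\sigma_0})$, and $N\le C$ when $\sigma_1=\sigma_0$.

Let $\phi_{\rm out}(\bar r)$ be a fixed cutoff, equal to one near $\bar r=0$ and supported where $m\le1$. In the cavity case let $\phi_{\rm in}=\phi_2(x/2x_d)$, and in the filled case let $\phi_{\rm in}=1$. Put
\[
U=\phi_{\rm out}\bigl(\phi_{\rm in}\zeta+(1-\phi_{\rm in})\zeta|_{x=x_d},\ \phi_{\rm in}\omega\bigr).
\]
Then $U(\sigma)$ belongs to the domain of $L$, and $U(\sigma_0)=\mathcal Jp$. In Sections~\ref{S7} and~\ref{S8} we assume that the solution exists on $[\sigma_0,\sigma_1]$ and that
\begin{equation}\label{boot}
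N\le2A,\qquad |\Pi_uU|\le\eps .
\end{equation}

\section{Barriers in the collapsing core}\label{S7}
This section concerns the cavity case and the particles with $x\le x_0$, including the center. We show that they form a light core and a thin layer that moves with the front. Let $\ell=re^\sigma/R_0$ be the actual rescaled radius, and put $\Gamma=e^{\beta\sigma/4}$. Constants in this section do not depend on $\delta_0$, $\delta_1$ or $x_0$ unless indicated.

\begin{lemma}[Core barriers]\label{core}
For $x\le x_0$ the following inequalities hold:
\begin{gather*}
{\rm(a)}\ \ |z|<\delta_1,\qquad {\rm(b)}\ \ w>-\delta_1,\qquad {\rm(c)}\ \ \ell^3w<1+\delta_0,\qquad {\rm(d)}\ \ w+\Gamma\tau>1-\delta_0,\\
{\rm(e)}\ \ \tau<\Gamma,\qquad {\rm(f)}\ \ w<\Phi:=\Gamma\tau^{1/2}e^{\sigma(\ell^2-0.81)}\ \ \text{where }\ell\le0.9 .
\end{gather*}
Moreover, $|w|\le2$ and $\varrho\le C$.
\end{lemma}
\begin{proof}
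Initially $\rho\ge1$, $w=0$ for $\ell\le1$, and $0\le w\le1+O(x_0)$. Also $w=1+O(x_0)$ wherever $\rho\ge2$. So (a)--(f) hold at $\sigma_0$. By \eqref{boot} and \eqref{front}, they hold on the edge $x=x_0$ at all times. Consider the first time at which one of them becomes an equality.

\step{Consequences up to the contact}
Call a point \emph{dense} if $\rho\ge\Gamma/\delta_0$, and \emph{light} otherwise. At dense points, (a) and (d) give $D\ge1-3\delta_0$, so $\rho$ increases with $r$. The dense points thus form an interval ending at the edge. On it $\ell\partial_\ell(\ell^2\nu)=(\alpha-1)\ell^2D$, and $\ell^2\nu=O(x_0)$ at the edge. With (c), this gives
\begin{equation}\label{dense}
\ell=1+O(x_0),\qquad D=1+O(\delta_0)\qquad\text{at dense points}.
\end{equation}
The density is largest at the edge, so $f\le Cx_0^5\le\delta_1/10$ everywhere. All points with $\ell\le0.9$ are light. At light points, with constants depending on $\delta_0$,
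\begin{equation}\label{light}
\varrho\le Ce^{-3\beta\sigma/4},\qquad \ell^2\nu\le Ce^{-3\kappa\sigma/4},\qquad f\le Ce^{-3\sigma/2}.
\end{equation}
By (e) and (f), $w\le o(1)$ for $\ell\le0.85$. By (c), $w\le1.7$ for $\ell\ge0.85$.

The right side of \eqref{Y} is now at most $Ce^{-\beta\sigma}\varrho^{\gamma-2\alpha}\le Ce^{-\beta\sigma}$ in absolute value. Initially $|Y|\le Ce^{-\beta\sigma_0}$, and no particle enters through the edge. Hence
\begin{equation}\label{Ybound}
|Y|\le Ce^{-\beta\sigma},\qquad |V|\le C\varrho+f .
\end{equation}
In particular, $V=o(1)$ at light points.

\step{Contacts in \textup{(a)}, \textup{(b)} and \textup{(c)}}
At $|z|=\delta_1$ we have $(\Lambda-w)\delta_1\ge0.3\,\delta_1>|fD|$, which excludes a contact in (a). At $w=-\delta_1$,
\[
\cP w\ge\Lambda\delta_1-2\delta_1(3\alpha\delta_1+f)>0,
\]
which excludes one in (b). For (c), note that $\ell^3\cP\ell^{-3}=3w-3+3\alpha D$. At a contact $w\ge1-O(x_0)$, and
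\[
\ell^3\cP\ell^{-3}-\frac{\cP w}w=2w+2D+\Lambda-3-\frac{fD}w>0 .
\]
This is impossible at a first contact.

\step{Contact in \textup{(d)}}
There $\Gamma\tau=1-\delta_0-w\le1$. By \eqref{Ybound}, $\Gamma\tau|V|\le\Gamma|Y|+f=O(\delta_1)$. Equations \eqref{pde} and \eqref{tau} give
\[
\cP(w+\Gamma\tau)=3(\alpha-1)w^2-\Bigl(\kappa+2\delta_0+\frac\beta4\Bigr)w+(1-\delta_0)\frac\beta4+O(\delta_1).
\]
We may assume that $2\delta_0+\beta/4\le\kappa$. The first two terms then sum to at least $-\kappa\beta/3\ge-\beta/6$. The right side is therefore positive, a contradiction.

\step{Contact in \textup{(e)}}
At a spatial minimum of $\rho$ we have $\divg\bu\le\divg\bv$. Thus $\dot\tau/\tau\le V-2z<\beta/4$, a contradiction.

\step{Contact in \textup{(f)}}
At $\ell=0.9$ we have $\Phi\ge(\delta_0\Gamma)^{1/2}>2$, so the contact has $\ell<0.9$. With $k=2\sigma\ell^2$, equation \eqref{tau} gives
\[
\frac{\cP\Phi}\Phi=\frac\beta4+\ell^2-0.81+k(1-z)-\alpha kD-\nu(k^2+5k)+D-z+\frac V2+\frac{D^2}{4\nu}.
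\]
Use $\alpha k|D|\le D^2/(8\nu)+2\alpha^2\nu k^2$. By \eqref{light}, $\nu k$ and $\nu k^2$ are $o(1)$. Since $w=\Phi\ge e^{-\sigma}$, also $fD/w=o(1)$. Therefore
\[
\frac{\cP\Phi}\Phi-\frac{\cP w}w\ge1+\frac{D^2}{8\nu}-(3\alpha-2)D .
\]
If $\ell\ge\frac12$, then $\nu=o(1)$. If $\ell\le\frac12$, then $|D|\le2\delta_1$. In both cases the right side is positive, which excludes the last contact.
\end{proof}

\begin{corollary}[Rough closeness near the front]\label{rough}
For $x_c\le x\le x_0$ we have $W\le C\delta_0$.
\end{corollary}
\begin{proof}
By \eqref{light}, the light points have rescaled mass $O(e^{-3\beta\sigma/4})=o(x_c^{\alpha/(\alpha-1)})$. Hence the particles with $x_c\le x\le x_0$ are dense. The bounds for $\zeta$, $\tilde w$ and $\tilde z$ follow from \eqref{dense} and (a). At dense points,
\begin{equation}\label{ratio}
\partial_m\rho^\alpha=\frac{e^{-\zeta}D}{\bar D}\,\partial_m\bar\rho^\alpha,
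\end{equation}
and the factor on the right is $1+O(\delta_0)$. At the innermost dense point, both $\varrho^\alpha$ and $\bar\varrho^\alpha$ are $o(x_c^{\alpha/(\alpha-1)})$. Integrating from there gives the bound for $\chi$.
\end{proof}

\section{Weighted and pointwise estimates}\label{S8}
We now improve the first inequality in \eqref{boot}. The linear theory controls $U$, and maximum principles turn this into a pointwise bound.

By \eqref{boot} and Corollary~\ref{rough}, $W$ is small throughout the region that defines $N$. There \eqref{exact} gives
\begin{equation}\label{der}
|\zeta_x|\le CNg,\qquad \bar\nu\bigl(|\chi_x|+|\zeta_x|+|\zeta_{xx}|\bigr)\le CENg .
\end{equation}
At a filled center, where $\bar\nu\asymp\xi^{-2}$, the bound for $\bar\nu\zeta_x$ needs one remark. The function $e^{3\zeta}$ is the volume average of $e^{-\chi}$ over the ball of radius $\xi$, and $\chi$ varies by $O(\xi^2N\eps)$ on that ball. Subtracting the equations for $w$ and $\bar w$, and using \eqref{Aexact}, \eqref{front} and \eqref{ref}, we get
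\begin{equation}\label{weq}
|\cP\tilde w+\Lambda\tilde w|\le CE^2\bigl(Ng+\mathbf 1_{m\ge1}\bigr).
\end{equation}

\begin{lemma}[Weighted estimate]\label{weak}
We have $\|\partial_\sigma U-LU\|=o(1)\eps$ and $\|U\|\le C\eps$, with $C$ independent of $A$.
\end{lemma}
\begin{proof}
Where both cutoffs equal one, \eqref{exact}, \eqref{zexact} and \eqref{der} show that \eqref{lin} holds up to $O(EA^2g^2)$. This error has norm $O(A^2\eps^2)$.

Where $\phi_{\rm out}$ varies, $\xi\asymp e^\sigma$. The errors in the two components are $O(A\eps\xi^b)$ and $O(A\eps\xi^{b-\Lambda})$. Their norm is $O(A\eps e^{-\sigma/2})$.

For $x\le2x_d$, every term of $\partial_\sigma U$ and of $LU$ is $O(A\eps)$. This follows from \eqref{der}, from $\bar\nu,\bar y=O(x)$, and from $|\zeta-\zeta|_{x=x_d}|\le CA\eps x_d$ on $[x_d,2x_d]$. This region has measure $O(x_d^{1/2})$ for both weights.

The first claim follows. Duhamel's formula bounds $\Pi_sU$, and \eqref{boot} bounds $\Pi_uU$.
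\end{proof}

\begin{proposition}[Pointwise estimate]\label{point}
For a suitable choice of the constants, \eqref{boot} implies $N\le A$.
\end{proposition}
\begin{proof}
We treat three regions.

\step{The middle region}
This is $x_0\le x\le X$ in the cavity case and $\xi\le e^X$ in the filled case. On a slightly larger region, \eqref{der} shows that $\zeta$ and $\chi$ are Lipschitz in $\xi$ with constant $O(N\eps)$. By \eqref{Aexact} and \eqref{weq}, $\tilde w$ solves a uniformly parabolic equation with bounded coefficients and source $O(N\eps)$. In the filled case we regard it as an equation on a ball of $\R^5$. By the Krylov--Safonov estimate, its H\"older norm on unit time intervals is $O((1+N)\eps)$.

By Lemma~\ref{weak} and integration by parts, the averages of $\zeta$, $\zeta_x$ and $\dot\zeta$ against a fixed smooth bump are $O(\eps)$. These are averages of $\zeta$, of $-\chi-3\zeta+o(\eps)$ and of $-\tilde w$. Take bumps of small diameter, and use the initial data for times close to $\sigma_0$. For every $h>0$ we obtain
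\begin{equation}\label{mid}
|\zeta|+|\chi|+|\tilde w|\le(hN+C_h)\eps\quad\text{in the middle region}.
\end{equation}
Here $C_h$ depends on $h$, $x_0$ and $X$, but not on $A$. Put $N_1=1+C_h+(h+x_0)N$. In the rest of the proof, $C$ is independent of $h$, $x_0$, $X$ and $A$.

\step{The front region}
Let $x_c\le x\le x_0$ in the cavity case. By Corollary~\ref{rough}, \eqref{Aexact} and \eqref{front},
\[
\cA=\bigl(\alpha-1+O(\delta_0)\bigr)x\,\partial_x^2+\bigl(\alpha+O(\delta_0)\bigr)\partial_x .
\]
Since $\alpha-(1+\vartheta)(\alpha-1)=\frac12$, the function
\[
\psi=\eps(2-x/x_0)+(x_c/x)^\vartheta\asymp g
\]
satisfies $\cP\psi\ge cg/x_0$. At $x=x_c$ we have $|\tilde w|\le1\le\psi$, and initially $\tilde w=0$. Comparison in \eqref{weq}, with \eqref{mid} at $x_0$, gives $|\tilde w|\le CN_1g$.

The right side of \eqref{zexact} is $O(x_0Ng)$, its damping is at least $0.9$, and $\dot g\ge-g/2$. Integration along particles gives $|\tilde z|\le CN_1g$. Integration of $\zeta_x$ from $x_0$ gives the same bound for $\zeta$. Finally, integrate \eqref{ratio} from $x_c$. Since $\bar\varrho^\alpha\asymp x^{\alpha/(\alpha-1)}$, we get
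\[
|\chi|\le C\frac{x_c}x+CN_1x^{-\frac\alpha{\alpha-1}}\int_{x_c}^xx^{\frac1{\alpha-1}}g\le CN_1g .
\]
Thus $W\le CN_1g$ in the front region.

In both cases, we can now integrate \eqref{zexact} along particles in the middle region. With \eqref{mid}, this gives $|\tilde z|\le CN_1\eps$. Hence $W\le C_XN_1g$ there.

\step{The exterior region}
For $x\ge X$, put
\[
\psi_0=\eps\,\xi^b(1+\bar r)^{-b}(2-e^{X-x})\asymp g,\qquad \psi_1=\xi^{-\Lambda}(1+\bar r)^{-n}\psi_0\asymp Eg .
\]
The coefficients of $\cA$ and the functions $w,\bar w,f$ are $O(E)$, and $E\le e^{-X}e^{X-x}$. For large $X$, therefore,
\[
\dot\psi_0\ge ce^{X-x}g,\qquad
\min\bigl\{\cP\psi_1+\Lambda\psi_1,\ \dot\psi_1+(\Lambda-w+f)\psi_1\bigr\}\ge ce^{X-x}Eg .
\]
The sources in \eqref{weq} and \eqref{zexact} are $O(E^2Ng+E^2\mathbf 1_{m\ge1})$, and $|\dot\zeta|\le ENg$. Where $m\ge1$ we have $\xi\ge ce^\sigma$, so $E=o(1)e^{X-x}g$. The perturbation vanishes initially in this region, and $\tilde w=0$ at the wall. Comparison gives
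\[
|\zeta|+\frac{|\tilde w|+|\tilde z|}E\le\bigl(C_XN_1+Ce^{-X}N\bigr)g .
\]
Every unit interval in $x$ contains a point where $|\zeta_x|\le2\sup|\zeta|$. At that point $|\chi|\le C\sup|\zeta|$. By \eqref{exact} and \eqref{ref},
\[
|\chi_x|\le C\bigl(|\chi|+|\zeta|+(|\tilde w|+|\tilde z|)/E\bigr).
\]
Gronwall's inequality on the interval gives the same bound for $\chi$.

\step{Choice of the constants}
Altogether,
\[
N\le C_X\bigl(1+C_h+(h+x_0)N\bigr)+Ce^{-X}N .
\]
Choose $X$, then $x_0$, then $h$, so that the total coefficient of $N$ on the right is at most $\frac12$. This bounds $N$ by a constant independent of $A$ and $\sigma_0$. We take $A$ larger than this constant and than the initial bound for $N$.
\end{proof}

\section{Selection of the data and proof of the main theorem}\label{S9}
It remains to choose $p$ and to remove the wall.

\begin{proof}[Proof of Theorem~\ref{main}]
We first work on the ball of radius $R$.

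\step{Selection of the data}
Put $P=\Pi_uU$, so that $P(\sigma_0)=p$. As long as $|P|\le\eps$, Proposition~\ref{point} and continuity give $N\le A$. Together with Lemma~\ref{core}, this bounds $\rho$, $1/\rho$, $u$ and $v$ on bounded intervals of $\sigma$. By Proposition~\ref{local}, the solution continues. At any such time with $|P|=\eps$, Theorem~\ref{split} and Lemma~\ref{weak} give
\[
\frac{\mathrm d}{\mathrm d\sigma}\frac{|P|^2}{\eps^2}\ge2b-b-o(1)>0 .
\]
Suppose that every $p$ leads to a first time $\sigma^*(p)$ with $|P|=\eps$. The crossing is transversal, so $\sigma^*$ is continuous. Then $p\mapsto\eps(\sigma_0)P(\sigma^*)/\eps(\sigma^*)$ retracts a closed ball of $\cH_u$ onto its boundary. This contradicts Brouwer's theorem. Hence some $p$ gives a solution with $N\le A$ for all $\sigma\ge\sigma_0$, that is, for all $t<T$.

\step{The singularity}
For this solution, $W\to0$ as $\sigma\to\infty$ on compact sets of $x$. Moreover, $W$ is small outside the core, and $\varrho$ and $w$ are bounded in the core. By \eqref{far} and \eqref{ref},
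\[
\|\rho\|_\infty\asymp e^{\beta\sigma},\qquad \|\bu\|_\infty\asymp e^{(\Lambda-1)\sigma},\qquad \rho\le Cr^{-\beta},\qquad |u|\le Cr^{1-\Lambda}.
\]
This proves \eqref{rates} and the bounds away from the origin. The scaling symmetry of \eqref{NS} maps this ball to any other ball.

\step{The whole space}
The time $T$ and all the bounds are independent of $R$. Let $R\to\infty$ along a sequence for which the selected parameters $p$ converge. By Proposition~\ref{local}, a subsequence of the solutions converges in $C^\infty_{\rm loc}([0,T)\times\R^3)$. The limit has the required data and obeys the same bounds. It has finite mass, and its energy and dissipation are finite by Fatou's lemma. On each interval $[0,T']$ with $T'<T$, the gradient of its flow map and the inverse of that gradient are bounded.

\step{Uniqueness}
Let $\mathbf X_1$ be this flow map. Let $\mathbf X_2$ be the flow map of a second solution as in the theorem. In Lagrangian coordinates, both solve
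\[
\rho_0\mathbf X_{tt}=\divg\bigl(\rho_0^\alpha\,\mathbb S(\nabla\mathbf X)\nabla\mathbf X_t-\rho_0^\gamma\,\mathbb P(\nabla\mathbf X)\bigr).
\]
The coefficients $\mathbb S$ and $\mathbb P$ are smooth, and $\mathbb S$ is positive definite on gradients of radial fields. Test the difference of the equations with $\mathbf Z_t$, where $\mathbf Z=\mathbf X_1-\mathbf X_2$. Finite energy and dissipation justify the integration by parts. Since $\nabla\partial_t\mathbf X_2$ and $\rho_0^{\gamma-\alpha}$ are bounded,
\[
\int_0^t\!\!\int_{\R^3}\rho_0^\alpha|\nabla\mathbf Z_t|^2\le C\int_0^t\!\!\int_{\R^3}\rho_0^\alpha|\nabla\mathbf Z|^2\le Ct^2\int_0^t\!\!\int_{\R^3}\rho_0^\alpha|\nabla\mathbf Z_t|^2 .
\]
Thus $\mathbf Z=0$ on a short interval, and by iteration on the common interval of existence.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
The lower bound is \cite[Theorem 1.1]{FHL}. For the upper bound, take the data of Theorem~\ref{main}. A global strong solution in the class of \cite{FHL} would have finite energy, with $\bu$ and $\nabla\bu$ bounded on $[0,T]$. It would coincide with the imploding solution, contrary to \eqref{rates}.
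\end{proof}

\end{document}
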